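\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand\R{{\mathbb R}}
\newcommand\Z{{\mathbb Z}}
\newcommand\T{{\mathbb T}}
\newcommand\E{{\mathbb E}}
\newcommand\cU{{\mathcal U}}
\newcommand\cN{{\mathcal N}}
\newcommand\cP{{\mathcal P}}
\newcommand\cL{{\mathcal L}}
\newcommand\cH{{\mathcal H}}
\newcommand\cX{{\mathcal X}}
\newcommand\cT{{\mathcal T}}
\newcommand\fp{{\mathfrak p}}
\newcommand\la{\lambda}
\newcommand\al{\alpha}
\newcommand\eps{\varepsilon}
\newcommand\one{{\mathbf 1}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\numberwithin{equation}{section}

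\begin{document}

\title{Euler Equations for a Generic Anharmonic Chain without Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the compressible Euler equations from Newton's equations for a
one-dimensional anharmonic chain of molecules, each with three internal
vibrational coordinates. The dynamics is Hamiltonian and contains no noise.
The potential is smooth and does not depend on the size of the system. For a
Baire generic potential we prove that local equilibrium is propagated under
the hyperbolic scaling, also in the presence of a slowly varying external
force, for as long as the solution of the Euler equations is smooth. The proof
replaces the ergodic hypothesis of the relative entropy method by a
quantitative condition on the stationary states of small entropy, and shows
that this condition is generic.
\end{abstract}

\keywords{anharmonic chain, hydrodynamic limit, Euler equations, Hamiltonian
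dynamics, relative entropy, generic potential}

\maketitle

\section{Introduction}

A large system that obeys Newton's laws is expected to reach equilibrium
locally, after which its conserved densities should evolve according to the
Euler equations. To prove this is one of the basic problems of statistical
mechanics, see Morrey \cite{Morrey}. Chains of anharmonic oscillators are the
simplest candidates, and it has been clear since the experiment of Fermi,
Pasta, Ulam and Tsingou \cite{fpu} that even there the sharing of energy
cannot be taken for granted. Recently Garrido, Komorowski, Lebowitz and Olla
\cite{GKLO} considered a weakly anharmonic chain driven at a non-resonant
frequency. They constructed, uniformly in its length, a periodic state in which
the energy is not shared but stays near the driven site.

Here we prove a result in the opposite direction. We consider an unpinned chain
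with a bounded anharmonicity of arbitrary strength, whose bonds are coupled to
internal vibrations of the molecules. An external force, for instance a
periodic one, may act on macroscopic scales of space and time. There is no
noise and no dissipation. We show that for a generic smooth potential a chain
of $N$ molecules started in local equilibrium remains in local equilibrium for
times of order $N$. As $N\to+\infty$, its stretch, momentum and energy follow
the Euler equations, as long as these have a smooth solution. In particular
the heat of compression is shared among all the degrees of freedom.

We use the relative entropy method of Yau \cite{Yau} and of Olla, Varadhan and
Yau \cite{OVY}. In its usual form it requires that all translation invariant
stationary states of finite specific entropy be mixtures of Gibbs measures. We
do not prove this. Our first observation is that the Gronwall inequality at the
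core of the method tolerates other stationary states, provided that their
currents satisfy a sufficiently sharp bound in terms of their entropy, see
\eqref{E}. Each instance of that bound is stable under small changes of the
potential. To show that it holds on a dense set we add to the potential a
remote well, which we call a trap. In the trap one internal coordinate moves
freely, and this motion switches on and off thin walls that reflect another
coordinate. A stationary state of bounded entropy then either contains trapped
molecules, and is almost Gibbsian, or avoids them, and pays for this in
entropy. The trapped molecules cause a new and smaller error. It is removed by
a second, rarer trap, and so on.

The result is one of Baire category. The topology allows large changes of the
potential at high energies, on sets of small Boltzmann weight, and the proof
uses this freedom as well as the internal coordinates. The problem remains open
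for any explicitly given anharmonic potential, such as that of \cite{fpu}. We
obtain no rate of convergence and say nothing about shocks.

We know of no earlier derivation of the Euler equations from a Hamiltonian
dynamics at fixed density and fixed interaction. With a conservative noise
added, they were derived for particle systems in \cite{OVY} and for anharmonic
chains in \cite{EO}. The role of the noise is to make the infinite system
ergodic, see \cite{FFL,LO}. Without noise, hydrodynamic limits are known for
integrable systems, such as hard rods \cite{BDS} and harmonic chains
\cite{DPST}, where they involve infinitely many conserved fields. Deng, Hani
and Ma \cite{DHM} obtain fluid equations for hard spheres through the Boltzmann
equation, in a limit of vanishing density. Canestrari, Liverani and Olla
\cite{CLO} derive the heat equation for a harmonic chain subject to an external
deterministic chaotic force. Several of our tools are borrowed. The use of
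category in ergodic theory goes back to Oxtoby and Ulam \cite{OU}. Small
scatterers produce a jump process as in Gallavotti's work on the Lorentz and
wind-tree models \cite{Gal}. The comparison of forward and backward time
averages is E.~Hopf's device. Commutators were used to propagate the effect of
a degenerate noise in \cite{LO,EPR}.

\section{Microscopic dynamics}

The chain consists of $N$ molecules labelled by $x\in\Z/N\Z$. The state of
site $x$ is
\[
z_x=(r_x,p_x,y_x,v_x)\in\R\times\R\times\R^3\times\R^3=\R^8 .
\]
Here $r_x=q_x-q_{x-1}$ is the stretch of a bond, $p_x=\dot q_x$ is the
momentum, and $y_x$, $v_x$ are the internal coordinates and their velocities.
The Hamiltonian is $\sum_xe_x$, where
\begin{equation}\label{ham}
e_x=\frac{p_x^2+|v_x|^2}{2}+U(r_x,y_x),\qquad
U(r,y)=\frac{r^2}{2}+V(y)+\nu W(r,y).
\end{equation}
The strength $\nu>0$ of the anharmonicity is arbitrary and is fixed throughout.
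With $F_x:=\partial_rU(r_x,y_x)$ the equations of motion are
\begin{equation}\label{dyn}
\begin{aligned}
\dot r_x&=p_x-p_{x-1},&
\dot p_x&=F_{x+1}-F_x+\frac1Nf\Big(\frac tN,\frac xN\Big),\\
\dot y_x&=v_x,& \dot v_x&=-\nabla_yU(r_x,y_x).
\end{aligned}
\end{equation}
The external force $f$ is a continuous function on $[0,+\infty)\times\T$,
$\T=\R/\Z$. The case $f=0$ is included.

We identify $U$ with the pair $(V,W)$. Let $\cU$ be the set of pairs
$V\in C^\infty(\R^3)$, $W\in C^\infty(\R^4)$ such that
\begin{equation}\label{class}
\begin{gathered}
V\ge0,\qquad \lim_{|y|\to\infty}V(y)=+\infty,\qquad
\int e^{-\beta V}\dd y<+\infty\quad\mbox{for all }\beta>0,\\
0\le W\le1,\qquad |\partial_rW|\le1 .
\end{gathered}
\end{equation}
We say that $U_n\to U$ if $V_n\to V$ and $W_n\to W$ locally uniformly with all
derivatives, and $e^{-\beta V_n}\to e^{-\beta V}$ in $L^1\cap L^\infty(\R^3)$
for all $\beta>0$. It suffices to require the latter for $\beta=1,1/2,1/3,\dots$,
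so $\cU$ is a complete metric space. By Baire's theorem a countable
intersection of open dense subsets of $\cU$ is dense.

The energy is a proper function, so \eqref{dyn} defines a global flow. It
preserves the Lebesgue measure. The conserved densities and their currents are
\[
\xi_x:=(r_x,p_x,e_x),\qquad j_x:=(p_x,\,F_{x+1},\,p_xF_{x+1}).
\]
They satisfy $|\xi_x|+|j_x|\le C(1+e_x+e_{x+1})$, with $C$ depending only on
$\nu$, and
\begin{equation}\label{cons}
\dot\xi_x=j_x-j_{x-1}+\frac1Nf\Big(\frac tN,\frac xN\Big)(0,1,p_x).
\end{equation}
For a local function $\varphi$ of the configuration we denote by $\varphi_x$
its translate by $x$.

\section{Main Results}

\subsection{Gibbs measures and entropy}

For $\la=(\beta\tau,\beta\fp,-\beta)\in\cP:=\R^2\times(-\infty,0)$ let
\[
\mu_\la(\dd z_0):=e^{\la\cdot\xi_0-G(\la)}\dd z_0,\qquad
G(\la):=\log\int_{\R^8}e^{\la\cdot\xi_0}\dd z_0 .
\]
We use the same symbol for products of copies of $\mu_\la$, and write
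$Q[\varphi]$ for the integral of $\varphi$ with respect to a measure $Q$. The
parameters $\beta,\tau,\fp$ are the inverse temperature, the tension and the
mean momentum. We have
\begin{equation}\label{means}
\begin{aligned}
\bar\xi(\la)&:=\mu_\la[\xi_0]=\nabla G(\la),\\
\bar\jmath(\la)&:=\mu_\la[j_0]=(\fp,\tau,\fp\tau)
=\nabla_\la\big(-\la_1\la_2/\la_3\big).
\end{aligned}
\end{equation}
The matrix $\nabla^2G$ is positive definite. The function $G$ and its
derivatives are jointly continuous in $(U,\la)$, and so is $\mu_\la$ in total
variation.

The relative entropy $H(Q|\mu)$ is convex and jointly lower semicontinuous. It
decreases under measurable maps and is superadditive when $\mu$ is a product.
It satisfies the entropy inequalities
\begin{equation}\label{ent}
Q[\varphi]\le H(Q|\mu)+\log\mu[e^\varphi],\qquad
Q(A)\le\frac{H(Q|\mu)+\log2}{\log(1+1/\mu(A))}.
\end{equation}
A \emph{state} is a translation invariant probability measure on
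configurations indexed by $\Z$. Its specific entropy relative to a single site
measure $\mu$ is
\[
h(Q|\mu):=\lim_{n\to+\infty}\frac1nH\big(Q_{[1,n]}\,|\,\mu^{\otimes n}\big)
=\sup_n\frac1nH\big(Q_{[1,n]}\,|\,\mu^{\otimes n}\big),
\]
where $Q_{[1,n]}$ is the marginal of $Q$. It is jointly lower semicontinuous
and affine in $Q$, and it equals the average of the specific entropies of the
ergodic components of $Q$. For these facts see \cite[Chapter 15]{Georgii} and
\cite[Appendix 1]{KL}.

\subsection{The hydrodynamic limit}

The Euler equations, in Lagrangian coordinates, for
$(\mathfrak r,\fp,\mathfrak e)=\bar\xi(\la(t,X))$ are
\begin{equation}\label{euler}
\partial_t\mathfrak r=\partial_X\fp,\qquad
\partial_t\fp=\partial_X\tau+f,\qquad
\partial_t\mathfrak e=\partial_X(\fp\tau)+f\fp .
\end{equation}
By \eqref{means} this is a symmetric hyperbolic system for $\la$, so it has
smooth solutions for smooth data and short times. To a solution we associate
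the local Gibbs measures
\[
\mu^N_t:=\bigotimes_{x\in\Z/N\Z}\mu_{\la(t,x/N)} .
\]
Let $P^N_t$ be the law at time $Nt$ of the solution of \eqref{dyn} with initial
law $P^N_0$. Our main result is the following.

\begin{theorem}\label{main}
There is a dense $G_\delta$ set $\cU_0\subset\cU$ such that the following holds
for every $U\in\cU_0$. Let $\la\in C^2([0,t_*]\times\T;\cP)$ be a solution of
\eqref{euler}, and suppose that $H(P^N_0|\mu^N_0)=o(N)$. Then
\begin{equation}\label{concl}
\lim_{N\to+\infty}\frac1NH(P^N_t|\mu^N_t)=0,\qquad t\in[0,t_*].
\end{equation}
\end{theorem}

The set $\cU_0$ does not depend on the force or on the solution. Some potentials
have to be excluded. For $W=0$ the variables $(r,p)$ form a harmonic chain, in
which thermal energy moves ballistically \cite{DPST}, whereas \eqref{euler}
leaves unchanged a temperature profile at rest under constant tension.

\subsection{Local equilibrium and the work done by the force}

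\begin{corollary}\label{cor}
In the setting of Theorem \ref{main} let $J\in C(\T)$, and let $\varphi$ be
either a bounded local function or a component of $\xi_0$. Then
\[
\lim_{N\to+\infty}P^N_t\Big[\,\Big|\frac1N\sum_xJ\Big(\frac xN\Big)\varphi_x
-\int_\T J(X)\,\mu_{\la(t,X)}[\varphi]\,\dd X\Big|\,\Big]=0,\qquad t\in[0,t_*].
\]
In particular the mean work per molecule done by the force up to time $Nt$
converges to $\int_0^t\int_\T f\fp\,\dd X\dd t'$.
\end{corollary}

Indeed, if $Y_N$ is the difference above, then
$\log\mu^N_t[e^{\gamma N|Y_N|}]\le C\gamma^2N+o(N)$ for small $\gamma>0$,
because $\mu_t^N$ is a product measure. It remains to use \eqref{ent} and
\eqref{concl} and to let $\gamma\to0$.

\subsection{Stationary states of small entropy}

Let $\cL$ be the Liouville operator of the infinite chain, given by \eqref{dyn}
with $x\in\Z$ and $f=0$. A \emph{test function} is a smooth compactly supported
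function of the variables in a finite interval of sites, called its
\emph{window}. A state $Q$ is \emph{stationary} if $Q[e_0]<+\infty$ and
$Q[\cL\varphi]=0$ for all test functions. Define
\begin{equation}\label{g}
g^\la:=j_0-\bar\jmath(\la)-A(\la)\big(\xi_0-\bar\xi(\la)\big),\qquad
A:=(\nabla\bar\jmath)(\nabla^2G)^{-1}.
\end{equation}
This is the current minus its linearization in the conserved quantities. For a
compact set $K\subset\cP$ and $\theta>0$ let
\begin{equation}\label{Lambda}
\Lambda_K(U,\theta):=\sup\Big\{\theta\,a\cdot Q[g^\la]-h(Q|\mu_\la)\Big\},
\end{equation}
the supremum being over $\la\in K$, $a\in\R^3$ with $|a|\le1$, and all
stationary states $Q$. The choice $Q=\mu_\la$ shows that $\Lambda_K\ge0$. Our
substitute for ergodicity is the condition
\begin{equation}\label{E}
\liminf_{\theta\to0}\;e^{1/\theta^2}\Lambda_K(U,\theta)\le1
\quad\mbox{for every compact }K\subset\cP.
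\end{equation}
Theorem \ref{main} is the combination of the next two results.

\begin{theorem}\label{thmA}
If $U\in\cU$ satisfies \eqref{E}, then the conclusion of Theorem \ref{main}
holds for $U$.
\end{theorem}

\begin{theorem}\label{thmB}
Condition \eqref{E} holds for all $U$ in a dense $G_\delta$ subset of $\cU$.
\end{theorem}

Theorem \ref{thmA} is proved in Section \ref{sec:hydro}. The proof of Theorem
\ref{thmB} occupies Sections \ref{sec:generic}--\ref{sec:gibbs}.

\section{Proof of the hydrodynamic limit}\label{sec:hydro}

\subsection{Some auxiliary estimates}

Fix $U_*\in\cU$ and a compact set $K\subset\cP$. Put $\al:=\frac12\min_K\beta$
and $\la^+:=\la+(0,0,\al)$.

\begin{lemma}\label{lm:const}
There are an open neighborhood $\cN$ of $U_*$ and a constant $C_0$ with the
following properties for all $U\in\cN$ and $\la\in K$. The quantities $G$,
$\nabla G$, $(\nabla^2G)^{\pm1}$, $A$ and $\mu_\la[e^{\al e_0}]$ are bounded
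in norm by $C_0$, and
\begin{align}
|g^\la|&\le C_0(1+e_0+e_1),\label{b1}\\
Q[e_0]+|Q[g^\la]|&\le C_0\big(1+h(Q|\mu_\la)\big)
&&\mbox{for every state }Q,\label{b2}\\
|\mu_{\la'}[g^\la]|&\le C_0H(\mu_{\la'}|\mu_\la)
&&\mbox{for every }\la'\in\cP.\label{b3}
\end{align}
\end{lemma}

\begin{proof}
The first bounds and \eqref{b1} follow from continuity, and \eqref{b2} follows
from \eqref{ent}. By \eqref{g} and Taylor's formula,
$\mu_{\la'}[g^\la]=O(|\la'-\la|^2)$ for $\la'$ near $\la$. Moreover
\[
H(\mu_{\la'}|\mu_\la)=\int_0^1t\,(\la'-\la)\cdot\nabla^2G\big(\la+t(\la'-\la)\big)
(\la'-\la)\,\dd t\ge c\min\{|\la'-\la|^2,1\}.
\]
This gives \eqref{b3} for $\la'$ near $\la$. For the other $\la'$ the entropy is
bounded below, and \eqref{b3} follows from \eqref{b2}.
\end{proof}

Let $\theta_0:=\al/(8C_0)$. To deal with the unboundedness of $g^\la$ we change
the reference measure. Since
$\log(\dd\mu_{\la^+}/\dd\mu_\la)=\al e_0-G(\la^+)+G(\la)$, every state of finite
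energy satisfies
\begin{equation}\label{tilt}
\theta\,a\cdot Q[g^\la]-h(Q|\mu_\la)
=-Q[\Psi^{\la,a}]-h(Q|\mu_{\la^+})+G(\la^+)-G(\la),
\end{equation}
where
\begin{equation}\label{Psi}
\Psi^{\la,a}:=\frac\al2(e_0+e_1)-\theta\,a\cdot g^\la\ \ge\ \frac\al4(e_0+e_1-1),
\qquad\theta\le\theta_0,\ |a|\le1 .
\end{equation}
The last inequality remains true if $C_0$ is replaced by $2C_0$ in \eqref{b1}.
As $\Psi^{\la,a}$ is continuous and bounded below, the right hand side of
\eqref{tilt} is upper semicontinuous in $Q$.

\subsection{Evolution of the relative entropy}

Let $U=U_*$ satisfy \eqref{E}, let $K$ be the range of the solution $\la$, and
put $H_N(t):=H(P^N_t|\mu^N_t)$. By \eqref{ent} the initial mean energy is
$O(N)$. By \eqref{cons} and Gronwall's inequality
\begin{equation}\label{energy}
P^N_t\Big[\sum_xe_x\Big]\le CN,\qquad t\le t_* .
\end{equation}
The flow preserves the Lebesgue measure. Hence, with $\la_x:=\la(t,x/N)$,
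\[
H_N(t)={\rm const}-P^N_t\Big[\sum_x\big(\la_x\cdot\xi_x-G(\la_x)\big)\Big].
\]
We differentiate this using \eqref{cons} and sum by parts:
\[
H_N'(t)=P^N_t\Big[\sum_x\Big(\partial_X\la_x\cdot j_x
-\partial_t\la_x\cdot\big(\xi_x-\bar\xi(\la_x)\big)
+\beta_xf_x\,(p_x-\fp_x)\Big)\Big]+O(1).
\]
Here $\beta_x,f_x,\fp_x$ are evaluated at $(t,x/N)$. The matrix
$\nabla\bar\jmath$ is symmetric, and $\nabla^2G$ maps $(0,\beta,0)$ to
$(0,1,\fp)$. Therefore \eqref{euler} reads
$\partial_t\la=A^T\partial_X\la+(0,\beta f,0)$. Also
$\partial_X\la\cdot\bar\jmath(\la)$ is a derivative in $X$, by \eqref{means}, so
its sum over the ring is $O(1)$. It follows that
\begin{equation}\label{dH}
H_N'(t)=P^N_t\Big[\sum_x\partial_X\la_x\cdot g^{\la_x}_x\Big]+O(1).
\end{equation}
In particular $H_N(t)\le CN$.

\subsection{Proof of Theorem \ref{thmA}}

Let $B:=1+\sup|\partial_X\la|$, $a:=\partial_X\la/B$ and $\theta\le\theta_0$. As
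in \eqref{tilt},
\begin{align*}
R_N(t)&:=\theta P^N_t\Big[\sum_xa_x\cdot g^{\la_x}_x\Big]-H_N(t)\\
&=-P^N_t\Big[\sum_x\Psi_x^{\la_x,a_x}\Big]
-H\Big(P^N_t\,\Big|\bigotimes_x\mu_{\la_x^+}\Big)
+\sum_x\big(G(\la_x^+)-G(\la_x)\big).
\end{align*}
We claim that
\begin{equation}\label{oneblock}
\limsup_{N\to+\infty}\frac1N\int_0^tR_N(t')\,\dd t'\le t\,\Lambda_K(U,\theta).
\end{equation}

Cut $[0,t]\times\T$ by a grid into rectangles $I\times J$ of diameter at most
$\delta$. In the second expression for $R_N$ replace $(\la,a)$, on each
rectangle, by its value at one point. By \eqref{energy} this changes the left
hand side of \eqref{oneblock} by $O(\delta)$. By superadditivity the entropy is
at least the sum of the entropies of the blocks $NJ$.

For one rectangle let $Q^N$ be the law of the configuration seen from a
uniformly chosen site of $NJ$ at a uniformly chosen time in $NI$. By
\eqref{energy} these laws are tight, and every limit point $Q$ is a state of
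finite energy. For a test function $\varphi$ we have
\[
\frac{\dd}{\dd t}P^N_t[\varphi_x]=NP^N_t[(\cL\varphi)_x]+O(1),
\]
so $Q^N[\cL\varphi]\to0$. The function $\cL\varphi$ is continuous and grows at
most linearly in $(r,p)$, so it is uniformly integrable. Hence $Q$ is
stationary. Superadditivity, convexity and lower semicontinuity, applied to the
marginals on $n$ consecutive sites for each $n$, give along the subsequence
\[
h(Q|\mu_{\la^+})\le\liminf_{N}\frac1{N|I||J|}\int_I
H\big((P^N_{t'})_{NJ}\,|\,\mu_{\la^+}\big)\,\dd t' .
\]
Likewise $Q[\Psi^{\la,a}]\le\liminf Q^N[\Psi^{\la,a}]$. By \eqref{tilt} the
rectangle contributes at most $|I||J|\Lambda_K(U,\theta)$ in the limit. Summing
over the rectangles and letting $\delta\to0$ we get \eqref{oneblock}.

Let $\bar h(t):=\limsup_NH_N(t)/N$. From \eqref{dH}, \eqref{oneblock} and
Fatou's lemma,
\[
\bar h(t)\le\frac B\theta\int_0^t\big(\bar h(t')+\Lambda_K(U,\theta)\big)\dd t',
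\qquad\mbox{so}\qquad \bar h(t)\le e^{Bt/\theta}\Lambda_K(U,\theta).
\]
By \eqref{E} the right hand side tends to zero along a sequence $\theta\to0$.
\qed

\section{Proof of Theorem \ref{thmB}}\label{sec:generic}

From now on $U_*$ and $K$ are arbitrary, and $\cN$, $C_0$, $\theta_0$ are as in
the previous section.

\subsection{Semicontinuity}

\begin{lemma}\label{lm:usc}
For $\theta\le\theta_0$ the function $\Lambda_K(\cdot,\theta)$ is upper
semicontinuous on $\cN$.
\end{lemma}

\begin{proof}
Let $U_k\to U$, and let $(\la_k,a_k,Q_k)$ attain $\Lambda_K(U_k,\theta)$ up to
$1/k$. We may assume that $(\la_k,a_k)\to(\la,a)$. Since $\Lambda_K\ge0$,
\eqref{tilt} and \eqref{Psi} show that the energies and the specific entropies
of the $Q_k$ are bounded. The reference measures converge in total variation,
so by \eqref{ent} a subsequence of $Q_k$ converges to a state $Q$.

For a test function $\varphi$, the functions $\cL\varphi$ computed with $U_k$
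converge locally uniformly, and have a common linear bound in $(r,p)$. So $Q$ is
stationary for $U$. The functions $\Psi^{\la_k,a_k}$ converge locally uniformly
and are bounded below. Passing to the limit in \eqref{tilt} gives
$\limsup_k\Lambda_K(U_k,\theta)\le\Lambda_K(U,\theta)$.
\end{proof}

\subsection{The effect of one trap}

We call $U\in\cU$ \emph{admissible} if $V(y)=|y|^2$ outside a compact set, $W$
has bounded first and second derivatives, and
\begin{equation}\label{poles}
W(r,y)=W_0(r,y)+\kappa\sum_{m=1}^3\frac{\sin y^m}{r^2+m^2},\qquad
y=(y^1,y^2,y^3),
\end{equation}
where $\kappa>0$ and $W_0(\cdot,y)$, $\nabla_yW_0(\cdot,y)$ extend to entire
functions for every $y$. The next lemma is proved in Appendix \ref{app:dense}.

\begin{lemma}\label{lm:dense}
Admissible potentials are dense in $\cU$. If $V(y)=|y|^2$ outside a compact set,
then $(V,W)$ is a limit of admissible potentials with the same $V$.
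\end{lemma}

The main step is the following result, proved in Section \ref{sec:trap}.

\begin{proposition}\label{prop:step}
For every $D>0$ there are positive constants $c_1,C_1,\rho_1$ and
$\theta_1\le\theta_0$ with the following property. For every admissible
$U\in\cN$, $0<\rho\le\rho_1$ and $0<\theta\le\theta_1$ there are potentials
$U_k=(V_k,W_k)\in\cU$ and compact sets $S_k\subset\R^3$, escaping to infinity,
such that
\begin{enumerate}
\item[(i)] $V_k=V$ and $W_k=W$ for $y\notin S_k$, and $V_k\ge D$ on $S_k$,
\item[(ii)] $\lim_k\int_{S_k}e^{-\beta V_k}\dd y<7\rho/\beta$ for every $\beta>0$,
\item[(iii)] $\limsup_k\Lambda_K(U_k,\theta)\le
\max\{\Lambda_K(U,\theta)-c_1\rho,\ C_1\theta\rho\}$.
\end{enumerate}
\end{proposition}

It is essential that the constants do not depend on $U\in\cN$.

\subsection{Iteration}

Let $\cN'\subset\cN$ be open and nonempty, and let $U^0\in\cN'$ be admissible. By
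the definition of the topology there are $D,\beta_0,\delta>0$ and an integer $R$
such that $\cN'$ contains every $(V,W)\in\cU$ with the following two properties:
\begin{itemize}
\item the derivatives of $W-W^0$ of order at most $R$ are smaller than $\delta$
on the closed ball of radius $R$,
\item $V=V^0$ outside a set $S\subset\{|y|>R\}$, $V\ge D$ on $S$, and
$\int_Se^{-\beta_0V}\dd y<\delta$.
\end{itemize}
Take the constants of Proposition \ref{prop:step} for this $D$. Put
$\delta_i:=2^{1-i}C_0\theta$ and $\rho^{(i)}:=\delta_i/c_1$. Let $\theta$ be so
small that
\[
\theta\le\min\{\theta_1,1/C_0\},\qquad C_1\theta<c_1/2,\qquad
\rho^{(0)}\le\rho_1,\qquad \sum_{i\ge0}7\rho^{(i)}/\beta_0<\delta .
\]
By \eqref{b2} we have $\Lambda_K(U^0,\theta)\le C_0\theta<\delta_0$.

Suppose that $U^i$ is admissible, that $\Lambda_K(U^i,\theta)<\delta_i$, and
that $U^i$ has the two properties above, with
$\int_Se^{-\beta_0V^i}\dd y\le\sum_{i'<i}7\rho^{(i')}/\beta_0$. Apply Proposition
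\ref{prop:step} with $\rho=\rho^{(i)}$. The right hand side of (iii) is smaller
than $\delta_{i+1}$. Thus for large $k$ the potential $U_k$ satisfies all the
requirements on $U^{i+1}$, except possibly admissibility. By Lemmas
\ref{lm:usc} and \ref{lm:dense}, a small change of $W_k$ makes it admissible and
preserves the other requirements.

After finitely many steps $\delta_i<e^{-1/\theta^2}$. By Lemma \ref{lm:usc} the
inequality $\Lambda_K(\cdot,\theta)<e^{-1/\theta^2}$ then holds on a nonempty
open subset of $\cN'$. Here $\theta$ can be taken arbitrarily small. Since $U_*$
and $\cN'$ were arbitrary, the interior of
\[
\big\{U\in\cU:\ \Lambda_K(U,\theta)<e^{-1/\theta^2}
\mbox{ for some }\theta\in(0,1/n)\big\}
\]
is dense for every $n$. We intersect these interiors over $n$ and over a
sequence of compact sets $K$ exhausting $\cP$. This proves Theorem \ref{thmB}.
\qed

\section{Proof of Proposition \ref{prop:step}}\label{sec:trap}

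\subsection{Construction of the trap}

Fix an admissible $U\in\cN$ and $\rho\le1$. For a large integer $k$ put
\[
\eps:=e^{-k^2},\qquad \eta:=\eps^4,\qquad n:=\lceil\eps^{-2}\rceil,\qquad
\ell:=\lceil k^2/\eps\rceil,\qquad L:=\eps\,n^{2\ell+1}.
\]
Let $(\sigma_m)_{m\in\Z}$ be a sequence with values in $\{0,1/n,\dots,1-1/n\}$
and period $n^{2\ell+1}$, in which every word of length $2\ell+1$ occurs exactly
once per period. Such sequences exist for every alphabet and every length, see
\cite{AEB}.

Let $\psi\ge0$ be a smooth even function supported in $[-1,1]$, with
$\psi(0)=2$. We require it to be nondecreasing on $(-\infty,0]$, and convex on
the part of this half line where $\psi\le1$. Let $0\le\chi_m\le1$ be smooth,
supported in the \emph{cell} $(m\eps,(m+1)\eps)$, and equal to $1$ on
$[m\eps+\eta,(m+1)\eps-\eta]$. Define
\[
M(s,u):=k^4\sum_{m,m'\in\Z}\chi_m(u)\,
\psi\Big(\frac{s-\sigma_m-m'}{\eta}\Big).
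\]
Thus, while $u$ is in the cell number $m$, the coordinate $s$ sees thin walls at
the points of $\sigma_m+\Z$.

Introduce coordinates $(s,u,w)$ by $y=(s,\,\eps^{-1}+u,\,\rho w/L)$, and denote
the components of $v$ by $(v^s,v^u,v^w)$. Consider the long thin box
\[
B_k:=\big\{|s|\le k^2,\ \ |w|\le k^2,\ \ -2k^2\le u\le L+2k^2\big\}.
\]
Let $0\le\zeta(y)\le1$ be smooth and equal to $1$ near $B_k$. We choose it so
that its support $S_k$ lies within distance $1$ of $B_k$ and $S_k\setminus B_k$
has volume at most $1/k$. Put
\begin{equation}\label{Uk}
\begin{aligned}
V_k&:=(1-\zeta)V+\zeta\Big(D+\frac{s^2+w^2}2+M(s,u)\Big),\\
W_k&:=(1-\zeta)W+\zeta W^{\rm tr},\qquad
W^{\rm tr}(r,s):=\frac12+\frac{\sin s}{2(r^2+1)} .
\end{aligned}
\end{equation}
Then $U_k\in\cU$, $U_k$ has bounded second derivatives, and (i) holds for large
$k$. We have $\dd y=(\rho/L)\,\dd s\,\dd u\,\dd w$, and the walls occupy a
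fraction at most $2\eta$ of each unit interval of $s$. So the limit in (ii)
equals $2\pi\rho e^{-\beta D}/\beta$. It remains to prove (iii).

\subsection{The limiting system}

Let $\cX$ be the disjoint union of $\R^8$ and $\R^7$. Define
$\Pi_k:\R^8\to\cX$ by
\[
\Pi_kz:=(r,p,s,w,v)\in\R^7\quad\mbox{if }y\in B_k,\qquad
\Pi_kz:=z\in\R^8\quad\mbox{otherwise.}
\]
We apply $\Pi_k$ to configurations site by site. A site with values in $\R^8$ is
of \emph{bulk} type, and a site with values in $\R^7$ is a \emph{trap}. At a bulk
site $e$ and $F$ are defined by $U$. At a trap they are defined by the potential
$D+(r^2+s^2+w^2)/2+\nu W^{\rm tr}(r,s)$.

Equip $\cX$ with the Lebesgue measure on $\R^8$ and $\rho$ times the Lebesgue
measure on $\R^7$. Define $G_\infty$ and $\mu_\la^\infty$ from it as before.
Define $g^\la_\infty$ and $\Psi_\infty^{\la,a}$ by \eqref{g} and \eqref{Psi},
with $G_\infty$ in place of $G$ and with the same function $\bar\jmath$. The
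objects associated with $U_k$ carry the index $k$, and those associated with $U$
carry no index. The computation that gave (ii) shows that $G_k\to G_\infty$ with
all derivatives and that $\Pi_k\mu^k_\la\to\mu_\la^\infty$ in total variation,
locally uniformly in $\la$.

In the rest of this section $c,C$ depend only on $\cN$, $K$ and $D$. We have
$e^{G_\infty}=e^G+\rho Z$, where $Z$ is a smooth positive function of $\la$
determined by $D$ and $\nu$. Hence, if $\rho_1$ is small, then for
$\rho\le\rho_1$ and $\la\in K$
\begin{equation}\label{close}
G_\infty(\la)-G(\la)\ge c\rho,\qquad
|g_\infty^\la-g^\la|\le C\rho(1+e_0)\ \mbox{ if $0,1$ are bulk sites}.
\end{equation}
Moreover the bounds of Lemma \ref{lm:const} up to \eqref{b2} hold, with $2C_0$
in place of $C_0$, for the limiting system and for $U_k$ with $k$ large.

We call \emph{visible} the types of the sites, all the variables of the bulk
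sites, and the variables $(r,p,s,v^s)$ of the traps. Test functions on $\cX^\Z$
depend only on visible variables. The operator $\cL$ acts on them with the types
held fixed. At a trap it is given by the potential
$(r^2+s^2)/2+\nu W^{\rm tr}(r,s)$, with no walls. Let $\iota_x$ be the map that
changes the sign of $v^s_x$ if $x$ is a trap, and is the identity otherwise. Let
$\cT$ be the event that there is at least one trap. The next two results are
proved in Sections \ref{sec:noise} and \ref{sec:gibbs}.

\begin{proposition}\label{prop:noise}
Let $Q_k$ be stationary for $U_k$, with $\sup_kh(Q_k|\mu^k_{\la_k})<+\infty$ for
some $\la_k\in K$. Suppose that $\Pi_kQ_k$ converges weakly to $Q$. Then
\begin{equation}\label{inv}
Q[\varphi\circ\iota_x]=Q[\varphi]\quad\mbox{and}\quad Q[\cL\varphi]=0
\end{equation}
for all $x$ and all test functions $\varphi$.
\end{proposition}

\begin{proposition}\label{prop:gibbs}
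Let $Q$ be a state on $\cX^\Z$ with $h(Q|\mu^\infty_\la)<+\infty$ that satisfies
\eqref{inv}.
\begin{enumerate}
\item[(a)] If $Q(\cT)<1$, then $Q(\,\cdot\,|\cT^c)$ is stationary for $U$.
\item[(b)] There is a translation invariant function $\la'$ of the visible
variables, with values in $\cP$, with the following property. On the event that
$\cT$ occurs and $0$ is a bulk site, the conditional law of $z_0$ given all the
other visible variables is $\mu_{\la'}$.
\end{enumerate}
\end{proposition}

\subsection{Proof of (iii)}

Let $(\la_k,a_k,Q_k)$ attain $\Lambda_K(U_k,\theta)$ up to $1/k$. As in Lemma
\ref{lm:usc}, the energies and specific entropies are bounded. Along a
subsequence that realizes the upper limit in (iii) we may assume that
$(\la_k,a_k)\to(\la,a)$ and $\Pi_kQ_k\to Q$. Entropy decreases under $\Pi_k$, so
\[
h(Q|\mu^\infty_{\la^+})\le\liminf_kh(Q_k|\mu^k_{\la_k^+}).
\]
The wall energy $M\ge0$ enters $\Psi_k^{\la_k,a_k}$ with a coefficient at least
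$\al/2-2C_0\theta>0$. Hence
$\Psi_k^{\la_k,a_k}\ge\Psi_\infty^{\la,a}\circ\Pi_k-o(1)$ on the preimage of any
compact set. These functions are also bounded below, by \eqref{Psi}. So
\eqref{tilt} gives
\[
\limsup_k\Lambda_K(U_k,\theta)\le\Gamma(Q):=
\theta\,a\cdot Q[g_\infty^\la]-h(Q|\mu_\la^\infty).
\]
Both propositions apply to $Q$. Since $\Gamma$ is affine, it is enough to bound
it for $Q':=Q(\,\cdot\,|\cT^c)$ and $Q'':=Q(\,\cdot\,|\cT)$, whenever these are
defined.

\emph{States without traps.} Let $h:=h(Q'|\mu_\la)$. Then
$h(Q'|\mu_\la^\infty)=h+G_\infty(\la)-G(\la)$. By \eqref{close} and \eqref{b2},
\[
\Gamma(Q')\le\theta\,a\cdot Q'[g^\la]-h-c\rho+C\theta\rho(1+h).
\]
Let $\theta_1$ be small. If $h>1$, the right hand side is negative, by
\eqref{b2}. If $h\le1$, it is at most $\Lambda_K(U,\theta)-c\rho/2$, because
$Q'$ is stationary for $U$.

\emph{States with traps.} Now let $h:=h(Q''|\mu_\la^\infty)$, and let $A_0$ be
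the event that both $0$ and $1$ are bulk sites. In almost every ergodic
component of the visible part of $Q''$ the parameter $\la'$ is constant. Let $b$
be the density of bulk sites in the component. By Proposition
\ref{prop:gibbs}(b), the law of $(z_0,z_1)$ given $A_0$ is
$\mu_{\la'}\otimes\mu_{\la'}$. Also the entropy of the single site marginal, and
therefore the specific entropy of the component, is at least
$bH(\mu_{\la'}|\mu_\la)$. Using \eqref{b3} and averaging over the components we
get
\[
|Q''[g^\la\one_{A_0}]|\le C_0h .
\]
The function $Y:=(1+e_0+e_1)\one_{A_0^c}$ satisfies
$\mu_\la^\infty[e^{\al Y}]\le1+C\rho$. By \eqref{ent}, $\al Q''[Y]\le2h+C\rho$.
Together with \eqref{close} this gives $|Q''[g^\la_\infty]|\le C(h+\rho)$. Hence
$\Gamma(Q'')\le C\theta\rho$ if $\theta_1\le1/C$.

This proves (iii), with $c_1=c/2$. \qed

\section{Proof of Proposition \ref{prop:noise}}\label{sec:noise}

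In this section constants may depend on $U$, $D$, $\rho$, on the entropy bound
and on the test function, but not on $k$. We call a quantity \emph{negligible}
if it is $O(e^{Ck}\eps^{1/2})$. Since $\eps=e^{-k^2}$, negligible quantities tend
to zero. Note that $Q_k[e_0]\le C$ by \eqref{ent}.

\subsection{Reduction to a finite ring}

Fix $k$. Let $\Phi_t$ be the flow on a ring of $N$ sites with the potential $U_k$
and $f=0$, and let $\cL_N$ be its generator. As the initial law we take
$P:=(Q_k)_{[1,N]}$.

For a test function $\varphi$ on $(\R^8)^\Z$ put
$\Theta_t:=\sum_x\varphi_x\circ\Phi_t$. The second derivatives of $U_k$ are
bounded, so the linearized flow is bounded in $\ell^1$, for $t\le k$, uniformly
in $N$. Hence each partial derivative of $\Theta_t$ is bounded uniformly in $N$.
The vector field grows linearly and $Q_k$ has second moments. So a cutoff
argument gives $Q_k[\cL\Theta_t]=0$. The operators $\cL_N$ and $\cL$ differ only
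at the sites $1$ and $N$. Therefore
\[
\frac{\dd}{\dd t}P[\Theta_t]=Q_k[(\cL_N-\cL)\Theta_t]
\]
is bounded uniformly in $N$, and $P[\Theta_t]/N\to Q_k[\varphi]$ as
$N\to+\infty$, uniformly in $t\le k$.

Let $z(t)$ be the image of the trajectory under $\Pi_k$. The map $\Pi_k$ is
continuous $Q_k$-almost everywhere. We can therefore choose $N=N_k\ge3k$ so that
\begin{equation}\label{ring}
\begin{gathered}
\mbox{the law of $z(t)$ seen from $x$, with $(t,x)$ uniform in
$[0,k]\times\Z/N\Z$,}\\
\mbox{converges to $Q$ as $k\to+\infty$.}
\end{gathered}
\end{equation}
The mean energy per site is conserved, hence bounded.

Let $\tilde\mu$ be the Gibbs measure with parameter $\la_k$ for the potential
\eqref{Uk} with $M$ replaced by $0$. For large $k$ we have
$\dd\mu^k_{\la_k}/\dd\tilde\mu\le2$ on a single site. Hence
\begin{equation}\label{CN}
H(P|\tilde\mu^{\otimes N})\le CN .
\end{equation}
The flow preserves $\mu^k_{\la_k}$. So the law at time $k$, with all velocities
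reversed, satisfies the same bound, with the sign of $\fp$ changed. The next two
subsections use only \eqref{CN} and the bound on the energy. They therefore apply
to the time reversed trajectory as well.

\subsection{Uncovering the walls}

According to its state at time $0$, a site is called \emph{quiet} if
$|y|+|v|\le k$. It is called a \emph{clock} if
\[
0\le u<L,\qquad |s|+|w|+|v|\le k,\qquad |v^u|\ge1/k .
\]
The other sites are \emph{irregular}. The $\tilde\mu$-probability of being
irregular tends to zero. By \eqref{CN}, superadditivity and \eqref{ent}, the
expected number of irregular sites under $P$ is $o(N)$. Since
$|\nabla_yU|\le C(1+|y|)$, a quiet site has $|y|+|v|\le e^{Ck}$ up to time $k$,
and it never reaches $S_k$.

For each clock we divide $[0,k]$ into \emph{rounds} at the times when
$u(0)+tv^u(0)\in\eps\Z$. There are at most $\ell+1$ rounds. Each has length
$\Delta\le k\eps$, and all but the first and the last have length at least
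$\eps/k$. Let $(s,v^s)$ be the values at the beginning of a round, and let $I$ be
the segment with endpoints $s$ and $s+v^s\Delta$. Let $\sigma$ be the symbol of
the cell that contains $u(0)+tv^u(0)$ during the round. We call the round
\begin{itemize}
\item \emph{exceptional}, if $\sigma+\Z$ comes within $\eps^{3/2}$ of an endpoint
of $I$,
\item a \emph{hit}, if it is not exceptional and $\sigma+\Z$ meets $I$,
\item a \emph{miss}, otherwise.
\end{itemize}
The rounds of a clock that follow its first exceptional round are discarded.

\begin{lemma}\label{lm:wall}
Let $k$ be large. Until its first exceptional round a clock stays in $B_k$, has
$|s|,|v^s|\le k^2/2$, and has constant $v^u$. During a miss $\nabla M$ vanishes
along its path. During a hit $\nabla M$ vanishes except in one time interval of
length at most $\eps^2$. At the end of this interval $s$ has the same value as at
its beginning, and $v^s$ has the opposite value up to an error $\eps^2$.
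\end{lemma}

The proof is given in Appendix \ref{app:wall}. We call this time interval a
\emph{reflection}.

We now uncover the initial configuration gradually. At the outset we uncover
everything except the cell numbers $\lfloor u_x(0)/\eps\rfloor$ of the clocks.
This determines all the rounds. Under $\tilde\mu^{\otimes N}$ the cell numbers
are conditionally independent and uniform over one period of $(\sigma_m)$. By the
choice of this sequence, the symbols of the $2\ell+1$ cells around each clock are
then independent and uniformly distributed.

We go through the rounds $i=1,2,\dots$ of all the clocks in the order of their
starting times $t_i$, breaking ties in a fixed way. At each round that has not
been discarded we uncover its symbol. If the round is exceptional, we also uncover
the cell number of that clock. By Lemma \ref{lm:wall} and induction, the data
uncovered before round $i$ determine $z(t)$ for $t\le t_i$, and under
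$\tilde\mu^{\otimes N}$ the symbol of round $i$ is uniform given these data. So
the conditional probability that round $i$ is exceptional is at most
$6\eps^{3/2}$. The conditional probability that it is a hit is
\begin{equation}\label{pi}
\pi_i=|v^s(t_i)|\Delta_i+O(\eps^{3/2})\le k^3\eps .
\end{equation}

Let $X_i$ be the indicator of a hit. Let $\omega_i$ be bounded weights, determined
by the data uncovered before round $i$. Successive conditioning gives
\begin{equation}\label{mart}
\tilde\mu^{\otimes N}\Big[\exp\sum_i\big(\omega_iX_i-(e^{\omega_i}-1)\pi_i\big)\Big]\le1 .
\end{equation}
By \eqref{ent} and \eqref{CN}, the expectation $\E$ under $P$ satisfies
\begin{equation}\label{mart2}
\E\sum_i\omega_iX_i\le CN+\E\sum_i(e^{\omega_i}-1)\pi_i .
\end{equation}
The same holds for exceptional rounds and their conditional probabilities. We draw
four conclusions.

\begin{enumerate}
\item[1.] Take the weight $\log k$ for exceptional rounds. Their expected number is
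at most $N\big(C+6k(\ell+1)\eps^{3/2}\big)/\log k=o(N)$.

\item[2.] Take $\omega_i=1$. The expected number of hits is at most $Ck^5N$.

\item[3.] Call a round \emph{crowded} if it starts during an earlier hit of another
clock at distance at most $k$. One hit makes at most $Ck^3$ rounds crowded. Take
$\omega_i=\log k$ for crowded rounds and $\omega_i=0$ otherwise. By \eqref{pi} and
the previous bound, the expected number of crowded hits is at most
$CN(1+k^{12}\eps)/\log k=o(N)$.

\item[4.] For a test function $\varphi$ whose window contains $0$ let
\[
Y_x:=\sum_{i\mbox{ \scriptsize at }x}\varphi_x(z(t_i))\,(X_i-\pi_i).
\]
Take $\omega_i=\pm k^{-1/2}\varphi_x(z(t_i))$, with a sign that depends only on the
site $x$. Since $v^s_0$ is bounded on the support of $\varphi$, \eqref{pi} gives
$\sum_i\omega_i^2\pi_i\le CN$. Summing \eqref{mart} over the $2^N$ choices of signs,
we find that $\exp(k^{-1/2}\sum_x|Y_x|)$ has mean at most $e^{CN}$ under
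$\tilde\mu^{\otimes N}$. Hence $\E\sum_x|Y_x|\le Ck^{1/2}N$.
\end{enumerate}

\subsection{The frequency of reflections}

Choose the site $x$ uniformly, and fix a number $d$ much larger than the window of
$\varphi$. By the above and Markov's inequality, the following hold with
probability tending to one. We have $|Y_x|\le k^{3/4}$. Among the sites $x'$ within
distance $d$ of $x$ there is no irregular site, no exceptional round and no crowded
hit, there are at most $k^6$ hits, and
$\int_0^k(r_{x'}^2+p_{x'}^2)\dd t\le k^2$.

On this event the visible variables near $x$ are H\"older continuous in time between
reflections, with exponent $1/2$ and constant $e^{Ck}$. This follows from
\eqref{dyn} and the Cauchy--Schwarz inequality. So their change during a round is
negligible, apart from the reversals of $v^s$ in the reflections. The rounds that
overlap a nearby hit have negligible total length. Put
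\[
c_x:=|v_x^s|\,\one\{x\mbox{ is a trap}\}.
\]
By \eqref{pi}, the sum of $\varphi_x(z(t_i))\pi_i$ over the rounds at $x$ differs
negligibly from $\int_0^k(c_0\varphi)_x(z(t))\dd t$. We conclude that
\begin{equation}\label{forward}
\frac1k\sum_{\mbox{\scriptsize hits }i\mbox{ \scriptsize at }x}\varphi_x(z(t_i))
-\frac1k\int_0^k(c_0\varphi)_x(z(t))\,\dd t\longrightarrow0
\quad\mbox{in probability.}
\end{equation}

\subsection{Invariance of the limit}

Let $t_i'$ be the end of round $i$. Apply \eqref{forward} to the time reversed
trajectory. When the good events for both directions of time occur, the two
trajectories have the same rounds at $x$. They also have the same hits, namely the
rounds that contain a reflection. Hence \eqref{forward} also holds with $z(t_i')$ in
place of $z(t_i)$.

There are no crowded hits near $x$. So for a hit at $x$ the visible variables near
$x$ of $z(t_i')$ and of $\iota_xz(t_i)$ differ negligibly. We compare the reversed
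statement for $\varphi$ with \eqref{forward} for $\varphi\circ\iota_0$ and obtain
\[
\frac1k\int_0^k\big(c_0(\varphi\circ\iota_0-\varphi)\big)_x(z(t))\,\dd t
\longrightarrow0\quad\mbox{in probability.}
\]
The integrand is bounded, so $Q[c_0(\varphi\circ\iota_0-\varphi)]=0$ by
\eqref{ring}. The function $c_0$ is invariant under $\iota_0$, and $\iota_0$ is the
identity where $c_0=0$. This gives the first identity in \eqref{inv}.

Next, on the good event $\varphi_x(z(t))$ has derivative $(\cL\varphi)_x(z(t))$
outside the reflections. In a reflection at $x+m$, belonging to round $i$, it changes
by $(\varphi\circ\iota_m-\varphi)_x(z(t_i))$, up to a negligible error. Its total
change over $[0,k]$ is bounded. We divide by $k$ and use \eqref{forward} at each site
$m$ of the window. This gives
\[
\frac1k\int_0^k\Big(\cL\varphi+\sum_mc_m(\varphi\circ\iota_m-\varphi)\Big)_x(z(t))\,\dd t
\longrightarrow0\quad\mbox{in probability.}
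\]
The integrand is continuous and grows at most linearly in $(r,p)$, so it is uniformly
integrable. By \eqref{ring} and the invariance under each $\iota_m$ we get
$Q[\cL\varphi]=0$. \qed

\section{Proof of Proposition \ref{prop:gibbs}}\label{sec:gibbs}

In this section we keep only the visible variables, and $e_x$ denotes their energy.
Since the entropy is finite, $Q$ has finite energy and its finite marginals are
absolutely continuous.

\subsection{Conditioning on the types}

Let $\chi\in C_c^\infty(\R)$ be equal to $1$ near $0$. Since
$|\cL e_x|\le C(1+e_{x-1}+e_x+e_{x+1})$, we have $\cL\chi(e_x/R)\to0$ in $L^1(Q)$ as
$R\to+\infty$. Multiply a test function by factors $\chi(e_x/R)$ and by indicators of
the types of finitely many further sites, and let $R\to+\infty$. This shows that
\eqref{inv} holds for the conditional law of $Q$ given the whole sequence of types,
for almost every such sequence. In particular (a) holds.

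Fix now a typical sequence of types with a trap at a site $o$, and let $\bar Q$ be the
conditional law. The finitely many coordinates that appear in each argument below have
finite energy under $\bar Q$. The countably many Lebesgue null sets that appear below
are $\bar Q$-null.

\subsection{Commutators}

In this subsection we number the sites so that $o=0$, and write $\mathsf v:=v^s_o$. The
\emph{positions} are the $q_x$ and the visible internal coordinates. A \emph{direction}
$b$ is a finitely supported vector with one component for each position. Let
$\partial_b$ be the derivative along $b$ in the positions, acting on $r_x=q_x-q_{x-1}$ by
the chain rule. Let $\partial'_b$ be the derivative along $b$ in the corresponding
velocities. Write $\cH$ for the formal sum $\sum_xe_x$, and $\nabla\cH$ for its gradient
in the positions. On $\{\mathsf v\neq0\}$ define
\[
D_b:=\partial_b-\frac{\partial_b\cH}{\mathsf v}\,\partial_{\mathsf v},\qquad
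D'_b:=\partial'_b-\frac{\partial'_b\cH}{\mathsf v}\,\partial_{\mathsf v}.
\]
These vector fields compensate the change of energy by means of $\mathsf v$. Let $b_*$ be
the unit direction of $s_o$. Note that $D'_{b_*}=0$. Put $\cL':=\cL-\mathsf vD_{b_*}$.
This is the Liouville operator with $s_o$ and $\mathsf v$ frozen. Let $b$ be a constant
direction, and let $b'$ be a direction that depends on the positions. Evaluating both
sides on each coordinate one finds
\begin{equation}\label{comm}
[D_b,\cL']=-D'_{\partial_b\nabla\cH},\qquad
[D_b,D'_{b'}]=D'_{\partial_bb'},\qquad
[D'_b,\cL']=D_b\ \mbox{ if }b\perp b_* .
\end{equation}

We say that a vector field $X$ is \emph{null} if $\bar Q[\,|\mathsf v|X\varphi]=0$ for all
test functions $\varphi$ that are supported in $\{\mathsf v\ne0\}$ and have a sufficiently
large window. Conjugation by $\iota_o$ turns $\cL=\cL'+\mathsf vD_{b_*}$ into
$\cL'-\mathsf vD_{b_*}$. So \eqref{inv} gives
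$\bar Q[\cL'\varphi]=\bar Q[\mathsf vD_{b_*}\varphi]=0$. Replacing $\varphi$ by
$|\mathsf v|\varphi$ and by $({\rm sign}\,\mathsf v)\varphi$, respectively, we see that
$\cL'$ and $D_{b_*}$ are null.

The commutator of two null fields that involve finitely many sites is null. So is the
commutator of such a field $X$ with $\cL'$. Indeed, $\cL'\varphi$ is a sum of test
functions multiplied by $1$, or by $p$ or $F$ at a site just outside the window, and these
factors are integrable and are not affected by $X$. Finally, a field $D'_b$ commutes with
multiplication by functions of the positions. So if it is null, it remains null after
multiplication by a smooth function of finitely many positions.

By \eqref{comm}, if $b$ is constant and $D_b$ is null, then
\begin{equation}\label{higher}
D'_{\partial_b^m\nabla\cH}\ \mbox{ is null for all }m\ge1 .
\end{equation}

Let $d_x$ be the direction with components $1$ at $q_x$ and $-1$ at $q_{x-1}$. Let $E_x$ be
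the span of $d_x$ and of the internal directions at $x$. The spaces $E_x$ are linearly
independent. Their sum consists of the directions whose $q$-components add up to zero. If
$U_x$ denotes the potential at site $x$, then $\nabla\cH=\sum_x\nabla U_x$, where
\[
\nabla U_x=(\partial_rU_x)\,d_x+\nabla_yU_x\in E_x .
\]

\begin{lemma}\label{lm:span}
The fields $D_b$ and $D'_b$ are null for every constant $b\in\bigoplus_xE_x$.
\end{lemma}

\begin{proof}
We prove this for $b\in\bigoplus_{|x|\le l}E_x$, by induction on $l$. By \eqref{higher} with
$b=b_*$ and $m=1$, the field $(\partial_r\partial_sW^{\rm tr})(r_0,s_0)D'_{d_0}$ is null. The
coefficient is nonzero on an open set of full measure. By a partition of unity in the
positions, $D'_{d_0}$ is null. By \eqref{comm}, so is $D_{d_0}$. This is the case $l=0$.

Assume the claim for $l$. Take $b=d_l+d_{-l}$ if $l\ge1$, and $b=d_0$ if $l=0$. Write $\pm$ for
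the sites $\pm(l+1)$. Then $\partial_br_\pm=-1$, and $\partial_b$ affects no other variable
outside $[-l,l]$. By \eqref{higher} and the induction hypothesis, $D'_{b_m}$ is null for
\[
b_m:=\partial_r^m\nabla U_++\partial_r^m\nabla U_-\in E_+\oplus E_-,\qquad m\ge1 .
\]
Let $O$ be the set where $r_+\ne r_-$, and where the sines and cosines of all the internal
coordinates at the two sites are nonzero. It is open and has full measure. We claim that the
$b_m$ span $E_+\oplus E_-$ at each point of $O$. Otherwise there are coefficients $\gamma_\pm$,
$\gamma'_\pm$, not all zero, for which the function
\[
t\longmapsto\sum_\pm\big(\gamma_\pm\partial_rU_\pm+\gamma'_\pm\cdot\nabla_yU_\pm\big)(r_\pm+t,y_\pm)
\]
has all derivatives equal to zero at $t=0$. By \eqref{poles} and \eqref{Uk} it is meromorphic in
$\mathbb C$, and so it is constant. The points $t=-r_\pm+m\sqrt{-1}$ are distinct. Here
$m=1,2,3$ for a bulk site, and $m=1$, $y^1=s$ for a trap. The coefficient of the double pole at
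such a point is a nonzero multiple of $\gamma_\pm\sin y^m_\pm$, so $\gamma_\pm=0$. The residue
is then a nonzero multiple of $(\gamma'_\pm)_m\cos y_\pm^m$, so $\gamma_\pm'=0$. This is a
contradiction.

Thus, locally on $O$, a constant $b'\in E_+\oplus E_-$ is a finite combination of the $b_m$ with
smooth coefficients. By a partition of unity $D'_{b'}$ is null, and by \eqref{comm} so is
$D_{b'}$.
\end{proof}

\subsection{Identification of the conditional law}

We return to the original numbering of the sites. Let $b\perp b_*$ be as in Lemma \ref{lm:span}.
Let $(X,\partial)$ be either $(D_b,\partial_b)$ or $(D'_b,\partial'_b)$. Let $i$ be a bulk site
away from the support of $b$, let $\mathsf w_i$ be the first component of $v_i$, and let
$Y:=\partial_{\mathsf w_i}-(\mathsf w_i/\mathsf v)\partial_{\mathsf v}$. Both $X$ and $Y$ are
null, and
\[
X(\mathsf w_i^2\phi)-Y\big(\mathsf w_i(\partial\cH)\phi\big)
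=\mathsf w_i^2\,\partial\phi-(\partial\cH)\big(\phi+\mathsf w_i\partial_{\mathsf w_i}\phi\big).
\]
The right hand side contains no derivative in $\mathsf v$. So we may remove the weight
$|\mathsf v|$ and the restriction $\mathsf v\neq0$, and the right hand side has zero mean under
$\bar Q$ for every test function $\phi$ with a large window.

Let $\varphi$ be a test function whose window contains $0$, and which vanishes unless $0$ is a
bulk site. Let $i$ and $\pm m$ be distinct sites outside this window, with $i>m+1$. We take for
$\partial$ the derivative in a component of $y_0$ or of $v_0$, or one of
\[
\partial_{r_0}-\tfrac12(\partial_{r_m}+\partial_{r_{-m}}),\qquad
\partial_{p_0}-\tfrac12(\partial_{p_m}+\partial_{p_{-m}}).
\]
In each case the $q$-components of $b$ add up to zero. We take for $\phi$ the product of $\varphi$
and of cutoffs $\chi(|z_x|/R)$ at the other sites involved. Let $R\to+\infty$, and integrate over
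the sequences of types in $\cT$. For the derivative in $r_0$ the result is
\[
Q\Big[\one_\cT\one\{i\mbox{ is bulk}\}\Big(\mathsf w_i^2\,\partial_{r_0}\varphi
-\big(F_0-\tfrac12(F_m+F_{-m})\big)\varphi\Big)\Big]=0,
\]
and similarly for the other seven derivatives.

Let $\mathcal I$ be the $\sigma$-algebra of translation invariant events. Put
\[
\begin{gathered}
\varrho:=Q(0\mbox{ is bulk}\,|\,\mathcal I),\qquad
T:=\varrho^{-1}Q[\mathsf w_0^2\,\one\{0\mbox{ is bulk}\}\,|\,\mathcal I],\\
\tau':=Q[F_0|\mathcal I],\qquad\fp':=Q[p_0|\mathcal I].
\end{gathered}
\]
Where $\varrho>0$ we have $0<T<+\infty$ almost surely, by absolute continuity and finiteness of the
energy. We average the last identities over $i$ and then over $m$. The $L^1$ ergodic theorem gives
\begin{equation}\label{kms}
Q\Big[\one_\cT\,\varrho\,\Big(T\,\partial\varphi
-\varphi\,\partial\big(e_0-\tau'r_0-\fp'p_0\big)\Big)\Big]=0
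\end{equation}
for each of the eight coordinate derivatives $\partial$ at the site $0$, with $\tau'$ and $\fp'$
treated as constants.

Up to null sets, $\mathcal I$ is contained in the $\sigma$-algebra generated by the sites other than
$0$. Take for $\varphi$ the product of a function of $z_0$ and a function of other sites. Then
\eqref{kms} says that, almost surely on the event in (b), the conditional law of $z_0$ multiplied by
$\exp\{(e_0-\tau'r_0-\fp'p_0)/T\}$ has zero gradient as a distribution on $\R^8$. This law is
therefore $\mu_{\la'}$, with $\la'=(\tau',\fp',-1)/T$. This proves (b), and completes the proof of
Theorem \ref{main}. \qed

\appendix

\section{Reflection by a thin wall. Proof of Lemma \ref{lm:wall}}\label{app:wall}

In $B_k$ the quantity $w^2+(v^w)^2$ is conserved, and
\[
\ddot u=-\partial_uM,\qquad \ddot s=-\partial_sM-s-\nu\,\partial_sW^{\rm tr}.
\]
While $\partial_sM=0$, the amplitude $(s^2+(v^s)^2)^{1/2}$ grows at a rate at most $\nu$. A reflection
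as in the lemma changes it by at most $\eps^2$. So, by induction over the rounds, it stays below
$k+\nu k+1$. In particular the force on $s$ other than that of the wall is at most $k^2$. As long as
$v^u$ is constant, $u$ moves by at most $k^2$, and the site stays in $B_k$.

Consider a round that is not exceptional. As long as no wall is touched, $s$ deviates from uniform
motion by at most $k^4\eps^2\ll\eps^{3/2}$, and $v^s$ changes by at most $k^3\eps$. In a miss the path
therefore stays at distance at least $\eps^{3/2}/2>\eta$ from $\sigma+\Z$.

In a hit $I$ has length at least $2\eps^{3/2}$, so $|v^s|\ge2\eps^{1/2}/k$. The path reaches the wall
with a speed $v_0\in[\eps^{1/2}/k,\,k^2/4]$. This happens at a time whose distance from both ends of the
round is at least $\eps^{3/2}/k^2\gg k\eta+\eps^2$. So $\chi_m(u)=1$ and $\partial_uM=0$ for a time
$\eps^2$ afterwards. The wall is then a fixed potential $M(s)$. Where $M\le k^4$, convexity gives
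$|M'|\ge M/\eta$. The work of the other forces, on the way in and on the way out, is at most
$2k^2\eta\ll v_0^2$. Hence $M$ stays below $k^4$.

While $M\le v_0^2/4$ the speed is at least $v_0/2$, so this part takes a time at most $2\eta/v_0$ each
way. While $M\ge v_0^2/4$ the outward acceleration is at least $v_0^2/(8\eta)$, so the particle turns
exactly once and leaves this region within a time $16\eta/v_0$. The total time is at most
$20\eta/v_0\le\eps^2$. The exit speed differs from $v_0$ by at most $4k^2\eta/v_0\le\eps^2$. Afterwards
the particle moves away from the wall. It meets no other wall in this round, since the walls are at
distance one from each other. \qed

\section{Density of admissible potentials. Proof of Lemma \ref{lm:dense}}\label{app:dense}

Let $(V,W)\in\cU$. Replace $V$ by $\zeta V+(1-\zeta)|y|^2$, where $0\le\zeta\le1$ is smooth, compactly
supported and equal to $1$ on a large ball. The new Boltzmann factor is at most
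$e^{-\beta V}+e^{-\beta|y|^2}$. So it converges to $e^{-\beta V}$ in $L^1\cap L^\infty$ as the ball
grows. This step is omitted if $V=|y|^2$ outside a compact set.

Next let $\delta>0$. Let $0\le\zeta'(r,y)\le1$ be smooth, compactly supported and equal to $1$ on the ball
of radius $1/\delta$, with $|\partial_r\zeta'|\le\delta/2$. The function $(1-\delta)\zeta'W+\delta/2$
takes values in $[\delta/2,1-\delta/2]$, and its derivative in $r$ is at most $1-\delta/2$ in absolute
value. Let $W_0$ be its convolution in $r$ with a narrow Gaussian. Then $W_0$ obeys the same bounds and has
bounded derivatives. Both $W_0$ and $\nabla_yW_0$ are entire in $r$. For $\kappa$ small compared with
$\delta$ the function \eqref{poles} satisfies \eqref{class}. As $\delta$, the width of the Gaussian and
$\kappa$ tend to zero, each sufficiently fast relative to the previous one, it converges to $W$ locally
uniformly with all derivatives. \qed

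\end{document}
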